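\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\overline{\mathbb{B}}{}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\Norm}{\lVert}{\rVert}

\title[Dimension-free first Betti number theorems]{Dimension-free first Betti number theorems for almost nonnegatively curved manifolds}
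\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first Betti number \(b\) of a closed Riemannian \(n\)-manifold with \(\diam^2\cdot\sec\ge-1/4\) is shown to be at most \(n\), with equality exactly when the manifold is homeomorphic to a torus. The constant in the theorem of Gromov and Yamaguchi, in its topological form, is thus independent of the dimension. The manifold fibres over the \(b\)-torus after multiplication by a ball, and without it when \(1/4\) is replaced by \(1/(9b)\). No exotic torus, of any dimension, is \(10^{-8}\)-flat.
\end{abstract}

\maketitle

\section{Introduction}

A closed connected Riemannian manifold \(M\) of dimension \(n\ge2\) is \emph{\(\varepsilon\)-nonnegatively curved} whenever its sectional curvature satisfies
\[
  \diam(M)^2\sec_M\ge-\varepsilon,
\]
and it is \emph{\(\varepsilon\)-flat} whenever \(\diam(M)^2\abs{\sec_M}\le\varepsilon\). When \(\varepsilon=0\), these are the nonnegatively curved and the flat manifolds. For small \(\varepsilon\), the two conditions describe collapse to a point, and they are the starting point of the theory of collapse under a lower curvature bound \cite{Yamaguchi,FY,KPT} and under a two-sided one \cite{GromovAF,BK,Ruh,CFG}.

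By Bochner's classical theorem \cite{Bochner}, nonnegative Ricci curvature implies that the first Betti number \(b_1(M)=\dim H^1(M;\R)\) is at most \(n\), with equality only for flat tori. Gromov \cite{GromovMS} and Gallot \cite{Gallot} extended the inequality to almost nonnegative Ricci curvature, where the equality case is due to Colding and Cheeger \cite{Colding,CC}. For the sectional curvature, Yamaguchi's \emph{pinching theorem} \cite{Yamaguchi} provides \(\varepsilon(n)>0\) such that if \(M\) is \(\varepsilon(n)\)-nonnegatively curved, then a finite cover of \(M\) fibres over the torus \(\T^{b_1(M)}\), and \(M\) is diffeomorphic to \(\T^n\) when \(b_1(M)=n\). The finite cover has recently been removed by Huang, Huang, Wang and Zhu \cite{HHWZ}.

All these results require a smallness that depends on the dimension. The fibration theorems of \cite{Yamaguchi,HHWZ} are moreover proved by contradiction through Gromov--Hausdorff limits, which gives no value for \(\varepsilon(n)\). A dependence on \(n\) can be unavoidable: Guzhvina \cite{Guzhvina} constructed \(O(n^{-2})\)-flat manifolds whose fundamental group is not virtually nilpotent, so that neither the almost flat manifold theorem \cite{GromovAF} nor the Fukaya--Yamaguchi theorem \cite{FY} holds with a universal constant. This leaves the problem of finding which conclusions of the theory survive when \(\varepsilon\) is fixed and \(n\) is arbitrary (see \cite[Question 7.22]{KLP} for an instance). Our first result settles it for the bound on the first Betti number and for the topological rigidity of the torus.

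\begin{theorem}\label{thm:main}
Let \(M\) be a closed connected Riemannian manifold of dimension \(n\) and let \(b=b_1(M)\). If \(M\) is \(\frac14\)-nonnegatively curved, then
\begin{enumerate}[(i)]
\item \(b\le n\), and \(b=n\) if and only if \(M\) is homeomorphic to \(\T^n\),
\item every nonzero class in \(H^1(M;\R)\) contains a smooth closed \(1\)-form without zeros,
\item \(M\times\B^b\) is the total space of a smooth fibre bundle over \(\T^b\) with compact connected fibres.
\end{enumerate}
\end{theorem}

Here \(\B^b\) is the closed unit ball of \(\R^b\). The constant \(\frac14\) is optimal in every dimension up to an absolute factor. Indeed, if \(N\) is a hyperbolic surface of genus two, the product of \(N\) with a small flat torus \(\T^{n-2}\) is \((\diam(N)^2+1)\)-nonnegatively curved and has \(b=n+2\). Although \(\pi_1(M)\) need not be virtually nilpotent, (iii) implies that its commutator subgroup is finitely presented, since it has finite index in the fundamental group of the fibre.

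The ball in (iii) can be dropped at the price of a constant that depends on the dimension of the torus, but still not on that of \(M\). This makes Yamaguchi's pinching theorem effective.

\begin{theorem}\label{thm:fibration}
Let \(M\) be a closed connected Riemannian manifold of dimension \(n\) and let \(k\ge1\). If \(M\) is \(\frac1{9k}\)-nonnegatively curved, then every epimorphism \(\pi_1(M)\to\Z^k\) is induced by a smooth fibre bundle \(M\to\T^k\) with connected fibres. In particular, if \(M\) is \(\frac1{9n}\)-nonnegatively curved and \(b_1(M)=n\), then \(M\) is diffeomorphic to \(\T^n\).
\end{theorem}

The proofs do not pass to a limit space, and they do not split off one line after another, which would accumulate errors. We attach instead to \emph{every} cohomology class a weak KAM solution in the sense of Fathi \cite{Fathi}, which plays the part of the Busemann function in the splitting theorem \cite{CG}. (Such solutions have been studied under nonnegative Ricci curvature in \cite{CW}.) A linear relation between classes turns the corresponding combination of solutions into a function on \(M\), whose slope is small by Toponogov's theorem. The resulting estimate does not depend on the number of terms in the relation (Proposition~\ref{prop:additivity}): the gradients depend on the class like the quasi-linear maps of Kalton and Peck \cite{KP}. Theorem~\ref{thm:fibration} follows by approximating this dependence by a linear one, which costs a factor \(\sqrt k\). For Theorem~\ref{thm:main} no linear approximation is needed, because the absence of critical points, as in Grove and Shiohama's theory \cite{GS}, only involves convex combinations of gradients.

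Under a two-sided bound, finally, an estimate on the holonomy of short loops identifies the smooth structure as well. The almost flat manifold theorem therefore does hold with a universal constant when the first Betti number is maximal.

\begin{theorem}\label{thm:smooth}
Let \(M\) be a closed connected Riemannian manifold of dimension \(n\). If \(M\) is \(10^{-8}\)-flat and \(b_1(M)=n\), then \(M\) is diffeomorphic to \(\T^n\).
\end{theorem}

We do not know whether the constant in Theorem~\ref{thm:fibration} can be taken independent of \(k\), nor whether the upper curvature bound is needed in Theorem~\ref{thm:smooth}. Our results say nothing when \(b_1(M)=0\); in particular they do not answer the question in \cite{KLP}, which concerns simply connected manifolds.

\section{Primitives, rays and comparison}\label{sec:prelim}

After a rescaling, an \(\varepsilon\)-nonnegatively curved manifold satisfies
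\begin{equation}\label{eq:normalisation}
 \sec_M\ge-1\qquad\text{and}\qquad\diam(M)=D,
\end{equation}
with \(D=\sqrt\varepsilon\). We assume \eqref{eq:normalisation} from now on.

\subsection{Primitives and the stable norm}
We fix an epimorphism \(\rho\colon\pi_1(M)\to\Lambda\cong\Z^k\) with \(k\ge1\), the associated Riemannian covering \(\Mh\to M\) with deck group \(\Lambda\), and a point \(o\in\Mh\). We set
\[
 X=\operatorname{Hom}(\Lambda,\R)\subseteq H^1(M;\R),
\]
so that \(\Lambda\) is a lattice in the dual space \(X^*\) and \(\T^k=X^*/\Lambda\). A function \(f\colon\Mh\to\R\) is a \emph{primitive} of \(\alpha\in X\) whenever
\[
 f(\gamma x)=f(x)+\alpha(\gamma)\qquad\text{for all \(x\in\Mh\) and \(\gamma\in\Lambda\).}
\]
The primitives of \(0\) are the functions on \(M\), and the differential of a smooth primitive of \(\alpha\) is a closed \(1\)-form on \(M\) in the class \(\alpha\). Let \(\Norm\alpha\) be the least Lipschitz constant of a primitive of \(\alpha\), which is attained by the Arzel\`a--Ascoli theorem. This defines the \emph{stable norm} on \(X\) (see \cite{GromovMS,Bangert}). We write \(\Norm\cdot_*\) for the dual norm and
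\[
 \Sigma=\{\alpha\in X:\Norm\alpha=1\}.
\]

\begin{lemma}\label{lem:norm}
Let \(\alpha\in X\) and \(\lambda,C\ge0\). If \(\abs{\alpha(\gamma)}\le\lambda\dist(o,\gamma o)+C\) for all \(\gamma\in\Lambda\), then \(\Norm\alpha\le\lambda\).
\end{lemma}

\begin{proof}
The function \(x\mapsto\inf_{\gamma\in\Lambda}\bigl(\alpha(\gamma)+\lambda\dist(x,\gamma o)\bigr)\) is finite at \(o\), and is therefore a \(\lambda\)-Lipschitz primitive of \(\alpha\).
\end{proof}

\subsection{Calibrated primitives}
Given a \(1\)-Lipschitz function \(f\colon\Mh\to\R\) and \(x\in\Mh\), we consider the set
\[
 V_f(x)=\bigl\{v\in T_x\Mh:\abs v=1\text{ and }f(\exp_x(-tv))=f(x)-t\text{ for all }t\ge0\bigr\}.
\]
If \(v\in V_f(x)\), then \(t\mapsto\exp_x(-tv)\) is a minimising ray, and \(\nabla f(x)=v\) provided that \(f\) is differentiable at \(x\).

\begin{definition}
A primitive \(f\) of \(\alpha\in\Sigma\) is \emph{calibrated} whenever it is \(1\)-Lipschitz and \(V_f(x)\ne\varnothing\) for every \(x\in\Mh\). We denote by \(V_\alpha(x)\) the union of the sets \(V_f(x)\) over all the calibrated primitives \(f\) of \(\alpha\).
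\end{definition}

\begin{lemma}\label{lem:existence}
Every \(\alpha\in\Sigma\) has a calibrated primitive.
\end{lemma}

Lemma~\ref{lem:existence} is a case of the weak KAM theorem \cite{Fathi}; it has a short direct proof.

\begin{proof}[Proof of Lemma~\ref{lem:existence}]
Let \(g\) be a \(1\)-Lipschitz primitive of \(\alpha\) and set, for \(t\ge0\),
\[
 Q_tg(x)=t+\min\{g(y):\dist(x,y)\le t\}.
\]
Since \(\Mh\) is a proper geodesic space, \(Q_tg\) is a \(1\)-Lipschitz primitive of \(\alpha\), \(Q_tg\ge g\) and \(Q_{s+t}=Q_sQ_t\). In particular \(Q_tg\) is nondecreasing in \(t\), and \(Q_tg-g\) is a \(2\)-Lipschitz function on \(M\).

Assume that \(\eta=\min(Q_tg-g)>0\) for some \(t>0\). Then \(g(x)-g(y)\le t-\eta\) whenever \(\dist(x,y)\le t\). Subdividing a minimising geodesic, we get
\[
 \abs{\alpha(\gamma)}=\abs{g(\gamma o)-g(o)}\le(t-\eta)\Bigl(\frac{\dist(o,\gamma o)}t+1\Bigr),
\]
and Lemma~\ref{lem:norm} gives the contradiction \(\Norm\alpha\le1-\eta/t\). Hence \(\min(Q_tg-g)=0\) and \(Q_tg\le g+2D\) for all \(t\).

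By Dini's theorem on \(M\), \(Q_tg\) converges uniformly as \(t\to\infty\) to a \(1\)-Lipschitz primitive \(f\), and \(Q_tf=f\) for all \(t\). For every \(x\) and \(t\) there is thus \(y\) with \(\dist(x,y)\le t\) and \(f(y)=f(x)-t\), and \(f\) decreases at unit rate along a minimising geodesic from \(x\) to \(y\). A limit of such geodesics as \(t\to\infty\) provides an element of \(V_f(x)\).
\end{proof}

\begin{lemma}\label{lem:closed}
The set \(\{(\alpha,v):\alpha\in\Sigma,\ x\in\Mh,\ v\in V_\alpha(x)\}\) is closed in \(\Sigma\times T\Mh\).
\end{lemma}

\begin{proof}
Let \(\alpha_j\to\alpha\), \(x_j\to x\) and \(v_j\to v\), where \(v_j\in V_{f_j}(x_j)\) and \(f_j\) is a calibrated primitive of \(\alpha_j\) with \(f_j(o)=0\). A subsequence of \((f_j)\) converges locally uniformly to a \(1\)-Lipschitz primitive \(f\) of \(\alpha\). The identity defining \(V_{f_j}\) passes to the limit. Hence \(v\in V_f(x)\) and, by compactness of the unit sphere, \(V_f(y)\ne\varnothing\) for every \(y\).
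\end{proof}

Calibrated primitives are smoothed in the standard way, with gradients that approach the compact convex set \(\conv V_\alpha(x)\).

\begin{lemma}\label{lem:smoothing}
For every \(\alpha\in\Sigma\) there are smooth primitives \(h^j\) of \(\alpha\) such that, whenever \(x_j\to x\) in \(\Mh\), the sequence \(\nabla h^j(x_j)\) is bounded and its limit points belong to \(\conv V_\alpha(x)\).
\end{lemma}

\begin{proof}
Let \(f\) be a calibrated primitive of \(\alpha\). We lift to \(\Mh\) a finite atlas of \(M\) by balls and a subordinate partition of unity, obtaining a locally finite partition of unity \((\chi_a)\). Let \(f_a^j\) be the convolution of \(f\), in the chart \(a\), with a nonnegative mollifier at scale \(1/j\). For large \(j\), the function \(h^j=\sum_a\chi_af_a^j\) is a smooth primitive of \(\alpha\), and
\[
 \dd h^j=\sum_a\chi_a\,\dd f_a^j+\sum_a(f_a^j-f)\,\dd\chi_a.
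\]
The second sum tends uniformly to \(0\). The covector \(\dd f_a^j(x_j)\) is an average of values \(\dd f(y)\) at points \(y\) tending to \(x\). Since \(\nabla f(y)\in V_\alpha(y)\) for almost every \(y\), the conclusion follows from Lemma~\ref{lem:closed}.
\end{proof}

\subsection{Comparison along rays}
The lower curvature bound enters Theorems~\ref{thm:main} and~\ref{thm:fibration} only through the next inequality, which is an identity for the Busemann functions of the hyperbolic space.

\begin{lemma}\label{lem:comparison}
Let \(f\colon\Mh\to\R\) be \(1\)-Lipschitz and let \(v\in V_f(x)\). For every unit vector \(u\in T_x\Mh\) and every \(s\ge0\),
\[
 f(\exp_x(su))-f(x)\le\log\bigl(\cosh s+\langle v,u\rangle\sinh s\bigr).
\]
\end{lemma}

\begin{proof}
Set \(r_t=\dist(\exp_x(su),\exp_x(-tv))\). Since \(f\) is \(1\)-Lipschitz, the left-hand side is at most \(r_t-t\). The hinge version of Toponogov's theorem, which requires only one of the two sides to be minimising \cite[Thm.\ 2.2]{CE}, yields
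\[
 e^{r_t}\le2\cosh r_t\le2\cosh s\cosh t+2\langle v,u\rangle\sinh s\sinh t.
\]
We multiply by \(e^{-t}\) and let \(t\to\infty\).
\end{proof}

\section{Almost additivity estimates}\label{sec:additivity}

This section is devoted to Proposition~\ref{prop:additivity} and to its smooth counterpart Proposition~\ref{prop:forms}, which contains (ii) in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:additivity}
Let \(\alpha_1,\dotsc,\alpha_m\in\Sigma\) and \(t_1,\dotsc,t_m\ge0\) satisfy \(\sum_it_i=1\) and \(\sum_it_i\alpha_i=0\).
\begin{enumerate}[(i)]
\item If \(f_i\) is a calibrated primitive of \(\alpha_i\), then \(f=\sum_it_if_i\) satisfies
\[
 \max f-\min f\le\log\cosh D.
\]
\item If \(x\in\Mh\) and \(v_i\in\conv V_{\alpha_i}(x)\), then
\[
 \abs[\Big]{\sum_it_iv_i}\le\tanh D.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let \(x\in\Mh\), \(v_i\in V_{f_i}(x)\) and \(v=\sum_it_iv_i\). By Lemma~\ref{lem:comparison} and the concavity of the logarithm, we have for every unit vector \(u\) and \(s\ge0\)
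\begin{equation}\label{eq:combined}
 f(\exp_x(su))-f(x)\le\log\bigl(\cosh s+\langle v,u\rangle\sinh s\bigr).
\end{equation}
Being a primitive of \(0\), the function \(f\) descends to \(M\) and has a minimum point. If \(x\) is such a point, the left-hand side of \eqref{eq:combined} is nonnegative, and letting \(s\to0\) shows that \(v=0\). Every point of \(M\) is reached from \(x\) by a geodesic of length at most \(D\), so that \eqref{eq:combined} gives (i).

For (ii), we can assume by convexity that \(v_i\in V_{\alpha_i}(x)\), that is, \(v_i\in V_{f_i}(x)\) for some calibrated primitives \(f_i\). If \(v\ne0\), we take \(u=-v/\abs v\) and \(s=D\) in \eqref{eq:combined}. In view of (i), we obtain
\[
 \frac1{\cosh D}\le\cosh D-\abs v\sinh D,
\]
which is equivalent to \(\abs v\le\tanh D\).
\end{proof}

\begin{proposition}\label{prop:forms}
Let \(\delta>\tanh D\) and \(\alpha_1,\dotsc,\alpha_m\in\Sigma\). There exist smooth closed \(1\)-forms \(\omega_i\) on \(M\) in the classes \(\alpha_i\) such that for all \(x\in M\) and \(t_1,\dotsc,t_m\ge0\), with \(\beta=\sum_it_i\alpha_i\),
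\begin{equation}\label{eq:forms}
 \abs[\bigg]{\,\abs[\Big]{\sum_it_i\omega_i(x)}-\Norm\beta\,}\le\delta\Bigl(\Norm\beta+\sum_it_i\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
We first note that for \(x\in\Mh\) and \(v_i\in\conv V_{\alpha_i}(x)\),
\begin{equation}\label{eq:vectors}
 \abs[\bigg]{\,\abs[\Big]{\sum_it_iv_i}-\Norm\beta\,}\le(\tanh D)\Bigl(\Norm\beta+\sum_it_i\Bigr).
\end{equation}
When \(\beta=0\), this is Proposition~\ref{prop:additivity}~(ii) up to a normalisation of the weights. Otherwise we apply that estimate to the family enlarged by \(\alpha_0=-\beta/\Norm\beta\), \(t_0=\Norm\beta\) and a unit vector \(v_0\in V_{\alpha_0}(x)\).

Let \(h_i^j\) be given by Lemma~\ref{lem:smoothing} for \(\alpha_i\). We claim that the forms \(\omega_i=\dd h_i^j\) satisfy \eqref{eq:forms} when \(j\) is large. If not, \eqref{eq:forms} fails along a subsequence at points \(x_j\), which we lift to a fixed compact subset of \(\Mh\), with weights normalised by \(\sum_it_i^j=1\). Along a further subsequence, \(x_j\to x\), \(t_i^j\to t_i\) and \(\nabla h_i^j(x_j)\to v_i\in\conv V_{\alpha_i}(x)\). Since \(\delta>\tanh D\), the limit contradicts \eqref{eq:vectors}.
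\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(ii)]
We take for \(\Lambda\) the quotient of \(H_1(M;\Z)\) by its torsion, so that \(X=H^1(M;\R)\). Since \(D=\frac12\), we can choose \(\delta\) with \(\tanh D<\delta<\frac12\). Proposition~\ref{prop:forms} with \(m=1\) gives in any class of \(\Sigma\) a closed form with \(\abs\omega\ge1-2\delta>0\).
\end{proof}

\section{Fibrations over the torus}\label{sec:fibrations}

We now turn the forms of Proposition~\ref{prop:forms} into submersions, and so obtain Theorem~\ref{thm:fibration} and the rest of Theorem~\ref{thm:main}. By Ehresmann's theorem, a submersion from a compact manifold to \(\T^k\) whose restriction to the boundary is also a submersion is a smooth fibre bundle. If the total space is connected and the induced map on fundamental groups is onto, the fibres are connected.

\subsection{Fibration of the manifold}

\begin{proof}[Proof of Theorem~\ref{thm:fibration}]
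Here \(D=1/(3\sqrt k)\), and we fix \(\delta\) with \(\tanh D<\delta<D\). By John's theorem applied to the unit ball of \(X^*\) (see \cite{Ball}), there are an inner product \((\cdot\,|\,\cdot)\) on \(X\), classes \(\alpha_1,\dotsc,\alpha_m\in\Sigma\) and weights \(c_i>0\) with \(\sum_ic_i=k\) such that for every \(\alpha\in X\)
\[
 (\alpha|\alpha)\le\Norm\alpha^2\qquad\text{and}\qquad\alpha=\sum_ia_i\alpha_i,\quad\text{where }a_i=c_i(\alpha|\alpha_i).
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:john}
 \sum_i\abs{a_i}\le\sqrt k\,\Bigl(\sum_ic_i(\alpha|\alpha_i)^2\Bigr)^{1/2}=\sqrt{k\,(\alpha|\alpha)}\le\sqrt k\,\Norm\alpha.
\end{equation}
Proposition~\ref{prop:forms}, applied to the \(2m\) classes \(\pm\alpha_i\), provides forms \(\omega_i^\pm\), which satisfy in particular \(\abs{\omega_i^++\omega_i^-}\le2\delta\). The closed form
\[
 L\alpha=\sum_ia_i\,\frac{\omega_i^+-\omega_i^-}2
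 =\sum_{a_i>0}\abs{a_i}\,\omega_i^++\sum_{a_i<0}\abs{a_i}\,\omega_i^--\sum_i\abs{a_i}\,\frac{\omega_i^++\omega_i^-}2
\]
belongs to the class \(\alpha\) and depends linearly on it. By \eqref{eq:forms} and \eqref{eq:john}, we have everywhere on \(M\)
\[
 \abs{L\alpha}\ge(1-\delta)\Norm\alpha-2\delta\sum_i\abs{a_i}\ge(1-3\delta\sqrt k)\Norm\alpha,
\]
which is positive when \(\alpha\ne0\). The map \(A\colon\Mh\to X^*\) defined by \(\alpha(A(x))=\int_o^xL\alpha\) is therefore a submersion. Since \(A(\gamma x)=A(x)+\gamma\), it descends to a submersion \(M\to\T^k\) that induces \(\rho\). This is a bundle with connected fibres, and hence a diffeomorphism when \(k=n\).
\end{proof}

\subsection{Fibration of the product with a ball}
With \(k=b_1(M)\), the next proposition is (iii) in Theorem~\ref{thm:main}, the case \(b_1(M)=0\) being trivial.

\begin{proposition}\label{prop:stable}
If \(\tanh D<\frac12\), then there exists a smooth fibre bundle \(M\times\B^k\to\T^k\) that induces \(\rho\).
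\end{proposition}

\begin{proof}
We fix \(\delta\) and \(\theta\) such that
\[
 \tanh D<\delta<\frac12\qquad\text{and}\qquad\frac\delta{1-\delta}<\theta<1.
\]
By compactness there are \(\alpha_1,\dotsc,\alpha_m\in\Sigma\) such that \(\max_i\alpha_i(z)\ge\theta\Norm z_*\) for all \(z\in X^*\). Let \(\omega_i=\dd h_i\) be the forms given by Proposition~\ref{prop:forms}, where \(h_i\) is a smooth primitive of \(\alpha_i\).

We take any smooth map \(A\colon\Mh\to X^*\) such that \(A(\gamma x)=A(x)+\gamma\), for instance by choosing smooth primitives of a basis of \(X\). The functions \(r_i=h_i-\alpha_i\circ A\) descend to \(M\). We define \(p\colon M\times X^*\to\T^k\) and \(\Phi\colon M\times X^*\to\R\) by
\[
 p(x,z)=A(x)-z\bmod\Lambda\qquad\text{and}\qquad\Phi(x,z)=\log\sum_ie^{r_i(x)+\alpha_i(z)}.
\]
We shall prove that for large \(R\) the set \(W=\{\Phi\le R\}\) is diffeomorphic to \(M\times\B^k\) and is fibred by \(p\).

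At a point \((x,z)\), we set
\[
 t_i=e^{r_i(x)+\alpha_i(z)-\Phi(x,z)}\qquad\text{and}\qquad\beta=\sum_it_i\alpha_i.
\]
Then \(\sum_it_i=1\) and \(\Phi(x,z)=\beta(z)+\sum_it_ir_i(x)-\sum_it_i\log t_i\). With \(C=\log m+\max_i\max_M\abs{r_i}\), it follows that
\begin{equation}\label{eq:Phi}
 \theta\Norm z_*-C\le\Phi(x,z)\le\beta(z)+C.
\end{equation}
Let \(R>C\). By \eqref{eq:Phi}, the set \(W\) is compact, \(\Phi(x,0)<R\), and the radial derivative \(\dd\Phi(x,z)[0,z]=\beta(z)\) is positive wherever \(\Phi\ge R\). Every ray from the origin in \(\{x\}\times X^*\) thus meets \(\{\Phi=R\}\) exactly once, and transversally. A radial reparametrisation identifies \(W\) with \(M\times\B^k\).

The map \(p\) is a submersion, it induces \(\rho\), and \(\ker\dd p\) consists of the vectors \((u,\dd A[u])\) with \(u\in T_xM\). On such a vector,
\[
 \dd\Phi\bigl[u,\dd A[u]\bigr]=\sum_it_i\bigl(\dd r_i[u]+\alpha_i(\dd A[u])\bigr)=\sum_it_i\omega_i[u].
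\]
The restriction of \(p\) to \(\partial W\) is therefore a submersion provided that \(\sum_it_i\omega_i(x)\ne0\) on \(\partial W\). There, \eqref{eq:Phi} yields
\[
 R-C\le\Norm\beta\,\Norm z_*\le\Norm\beta\,\frac{R+C}\theta.
\]
If \(R\) is large enough, we deduce that \(\Norm\beta>\delta/(1-\delta)\) on \(\partial W\), and then by \eqref{eq:forms}
\[
 \abs[\Big]{\sum_it_i\omega_i(x)}\ge(1-\delta)\Norm\beta-\delta>0.\qedhere
\]
\end{proof}

The numbers \(m\) and \(C\) in this proof are not controlled, but they only affect the radius \(R\) and not the condition on \(D\).

\subsection{Bound on the first Betti number}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(i)]
We can assume that \(b\ge1\). Let \(F\) be the compact connected fibre given by Proposition~\ref{prop:stable} with \(k=b\). The bundle becomes trivial when it is pulled back to \(\R^b\), so that \(\pi_1(F)\cong\ker\rho\) and the universal covers satisfy
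\[
 \widetilde M\times\B^b\cong\widetilde F\times\R^b.
\]
By Poincar\'e duality on \(\widetilde M\), we have for the compactly supported cohomology with integer coefficients
\begin{equation}\label{eq:duality}
 H_j(\widetilde M)\cong H_c^{n-j}(\widetilde M)\cong H_c^{n-j}(\widetilde M\times\B^b)\cong H_c^{n-b-j}(\widetilde F).
\end{equation}
Taking \(j=0\), we get \(H_c^{n-b}(\widetilde F)\cong\Z\), and hence \(b\le n\).

If \(b=n\), then \eqref{eq:duality} shows that \(H_j(\widetilde M)=0\) for \(j\ge1\). Thus \(M\) is aspherical and \(\pi_1(M)\) is torsion-free. Moreover \(H_c^0(\widetilde F)\ne0\), so that \(\widetilde F\) is compact and \(\ker\rho\) is finite, hence trivial. Consequently \(M\) is homotopy equivalent to \(\T^n\). A closed manifold with this homotopy type is homeomorphic to \(\T^n\): this is classical for \(n=2\), follows from \cite{Waldhausen} and the Poincar\'e conjecture for \(n=3\), and is proved in \cite[\S11.5]{FQ} for \(n=4\) and in \cite{HW} for \(n\ge5\). The converse implication is immediate.
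\end{proof}

\section{Characterisation of the standard torus}\label{sec:smooth}

In order to prove Theorem~\ref{thm:smooth}, we show that short loops have almost trivial holonomy, we deduce that every deck transformation is the end of a loop of diffeomorphisms of \(M\), and we check that this cannot happen on an exotic torus. In the first two steps we assume that
\begin{equation}\label{eq:twosided}
 \abs{\sec_M}\le1,\qquad D=10^{-4}\qquad\text{and}\qquad k=b_1(M)=n.
\end{equation}
By Theorem~\ref{thm:main}, we then have \(\pi_1(M)=\Lambda\). A Jacobi field \(J\) along a geodesic of speed \(s\) satisfies \(\abs{J''}\le s^2\abs J\).

\subsection{Holonomy of short loops}
Proposition~\ref{prop:additivity}~(ii) for the pair \(\pm\alpha\) shows that for all \(v,v'\in V_\alpha(x)\) and \(w\in V_{-\alpha}(x)\),
\begin{equation}\label{eq:pair}
 \abs{v+w}\le2D\qquad\text{and hence}\qquad\abs{v-v'}\le4D.
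\end{equation}
Since \(k=n\), these vectors almost fill the unit sphere.

\begin{lemma}\label{lem:onto}
Under \eqref{eq:twosided}, for every \(x\in\Mh\) and every unit vector \(u\in T_x\Mh\) there exists \(\alpha\in\Sigma\) such that \(\abs{u-v}\le12D\) for all \(v\in V_\alpha(x)\).
\end{lemma}

\begin{proof}
Choose \(v_\beta\in V_\beta(x)\) for each \(\beta\in\Sigma\). By Lemma~\ref{lem:closed} and \eqref{eq:pair}, we have \(\abs{v-v_\beta}\le5D\) for all \(\alpha\) in a neighbourhood of \(\beta\) and all \(v\in V_\alpha(x)\). A partition of unity on \(\Sigma\) then yields a continuous map \(q\colon\Sigma\to T_x\Mh\) such that \(\abs{q(\alpha)-v}\le5D\) for all \(v\in V_\alpha(x)\). By \eqref{eq:pair}, its odd part \(\bar q(\alpha)=\frac12(q(\alpha)-q(-\alpha))\) satisfies \(\abs{\bar q(\alpha)-v}\le6D\), so that \(\bar q(\alpha)/\abs{\bar q(\alpha)}\) is defined and lies within \(12D\) of \(v\). As a continuous odd map between spheres of dimension \(n-1\), \(\bar q/\abs{\bar q}\) is onto by the Borsuk--Ulam theorem.
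\end{proof}

\begin{lemma}\label{lem:holonomy}
Under \eqref{eq:twosided}, the injectivity radius of \(\Mh\) is at least \(\frac12\). Moreover, if \(\gamma\in\Lambda\) and if \(P\) is the parallel transport along a smooth path of length at most \(4D\) from \(x\) to \(\gamma x\), then
\[
 \abs{Pu-\dd\gamma[u]}\le\tfrac18\abs u\qquad\text{for all }u\in T_x\Mh.
\]
\end{lemma}

\begin{proof}
For \(\abs a\le1\), the second derivative of \(s\mapsto\log(\cosh s+a\sinh s)\) is at most \(1\). If \(f\) is a calibrated primitive of \(\alpha\in\Sigma\) and \(v\in V_f(x)\), Lemma~\ref{lem:comparison} thus gives
\begin{equation}\label{eq:upper}
 f(\exp_x\xi)-f(x)\le\langle v,\xi\rangle+\tfrac12\abs\xi^2\qquad\text{for all }\xi\in T_x\Mh.
\end{equation}
Given a geodesic loop in \(\Mh\) of length \(\ell>0\) and initial unit vector \(u\), Lemma~\ref{lem:onto} allows us to choose \(\alpha\) so that \(\langle v,u\rangle\le-\frac12\), and \eqref{eq:upper} with \(\xi=\ell u\) implies that \(\ell\ge1\). The conjugate radius being at least \(\pi\), the first assertion follows from Klingenberg's lemma.

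Next, let \(g\) be a calibrated primitive of \(-\alpha\). By Proposition~\ref{prop:additivity}~(i), the oscillation of \(f+g\) is at most \(2\log\cosh D\le D^2\). Applying \eqref{eq:upper} to both \(f\) and \(g\) and using \eqref{eq:pair}, we obtain
\begin{equation}\label{eq:taylor}
 \abs{f(\exp_x\xi)-f(x)-\langle v,\xi\rangle}\le\tfrac12\abs\xi^2+2D\abs\xi+D^2\le D\qquad\text{when }\abs\xi=\sqrt D.
\end{equation}
Let \(c\) be the given path and let \(\xi(\tau)\) be the parallel field along \(c\) issued from such a vector \(\xi\). The velocity of \(\tau\mapsto\exp_{c(\tau)}\xi(\tau)\) is the value \(J(1)\) of a Jacobi field with \(J(0)=\dot c(\tau)\), \(J'(0)=0\) and \(\abs{J''}\le D\abs J\). Therefore
\[
 \dist(\exp_x\xi,\exp_{\gamma x}P\xi)\le4D\cosh\sqrt D\le5D.
\]
Since \(\dd\gamma[v]\in V_f(\gamma x)\) and \(f\) is \(1\)-Lipschitz, the estimate \eqref{eq:taylor} at \(x\) and at \(\gamma x\) yields
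\[
 \abs{\langle Pv-\dd\gamma[v],P\xi\rangle}\le2D+4D+5D,
\]
that is, \(\abs{Pv-\dd\gamma[v]}\le11\sqrt D\). This holds for all \(\alpha\in\Sigma\) and \(v\in V_\alpha(x)\). By Lemma~\ref{lem:onto}, every unit vector \(u\) then satisfies \(\abs{Pu-\dd\gamma[u]}\le11\sqrt D+24D\le\frac18\).
\end{proof}

\subsection{Loops of diffeomorphisms}
The \emph{trace} of a smooth loop \((\phi_s)_{s\in[0,1]}\) of diffeomorphisms of \(M\), based at the identity, is the class in \(\pi_1(M,x)\) of the loop \(s\mapsto\phi_s(x)\). The traces form a subgroup.

\begin{proposition}\label{prop:loops}
Under \eqref{eq:twosided}, every element of \(\pi_1(M)\) is a trace.
\end{proposition}

\begin{proof}
The group \(\Lambda\) is generated by the elements \(\gamma\) such that \(\dist(o,\gamma o)\le2D\), so it suffices to treat one of those. Since \(\Lambda\) is abelian, the function \(x\mapsto\dist(x,\gamma x)\) descends to \(M\) and is bounded by \(4D\). By Lemma~\ref{lem:holonomy}, the minimising geodesic \(s\in[0,1]\mapsto\phi_s(x)\) from \(x\) to \(\gamma x\) is unique and depends smoothly on \(x\). The maps \(\phi_s\) commute with \(\Lambda\), \(\phi_0=\id\) and \(\phi_1=\gamma\).

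Given a unit vector \(u\in T_x\Mh\), we write the Jacobi field \(J(s)=\dd\phi_s[u]\) in a parallel orthonormal frame. We have \(J(0)=u\), \(\abs{J(1)-u}\le\frac18\) by Lemma~\ref{lem:holonomy}, and \(\abs{J''}\le16D^2\abs J\). Hence
\[
 \abs{J(s)-(1-s)J(0)-sJ(1)}\le2D^2\max_{[0,1]}\abs J.
\]
It follows that \(\max\abs J\le2\) and then that \(\abs{J(s)-u}\le\frac18+4D^2<1\), so that \(J(s)\ne0\).

The maps induced by \(\phi_s\) on \(M\) are thus coverings homotopic to the identity, and hence diffeomorphisms. They form a loop whose trace is \(\gamma\).
\end{proof}

\subsection{Smooth structures}
We use the following facts, in which all manifolds are closed and of dimension at least \(5\).
\begin{enumerate}[(a)]
\item By smoothing theory \cite[Essays I and IV]{KS}, a homeomorphism \(h\colon N'\to N\) of smooth manifolds has a class \(\sigma(h)\in[N,\mathrm{TOP}/\mathrm O]\), the space \(\mathrm{TOP}/\mathrm O\) being connected. If \(\sigma(h)\) is null-homotopic, then \(N'\) is diffeomorphic to \(N\). The class does not change when \(h\) is replaced by a topologically concordant homeomorphism or is precomposed with a diffeomorphism. Moreover, \(\sigma(S\circ h)=\sigma(h)\circ S^{-1}\) for a diffeomorphism \(S\) of \(N\), and \(\sigma(\id_Y\times h)=\sigma(h)\circ\mathrm{pr}_2\) for a smooth manifold \(Y\).
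\item Homotopic homeomorphisms onto a torus \(\T^m\) are topologically concordant, by the topological rigidity of \(\T^m\times[0,1]\) relative to its boundary \cite[Essay V, Appendix C]{KS}.
\end{enumerate}

\begin{proposition}\label{prop:standard}
Let \(M\) be a smooth manifold homeomorphic to \(\T^n\), with \(n\ge5\). If every element of \(\pi_1(M)\) is a trace, then \(M\) is diffeomorphic to \(\T^n\).
\end{proposition}

Proposition~\ref{prop:standard} is one more instance of the lack of symmetry of exotic tori; the action of linear maps on the smoothings of the torus is exploited in a similar way in \cite[\S3]{BKKT}.

\begin{proof}[Proof of Proposition~\ref{prop:standard}]
Let \(h\colon M\to\T^n\) be a homeomorphism. We choose loops of diffeomorphisms \(\phi^1,\dotsc,\phi^n\), smoothly parametrised by \(\R/\Z\), whose traces are mapped by \(h\) to the canonical basis of \(\Z^n\). We define diffeomorphisms of \(\T^n\times M\) and of \(\T^n\times\T^n\) by
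\[
 \Psi(t,x)=\bigl(t,\phi^1_{t_1}\circ\dotsb\circ\phi^n_{t_n}(x)\bigr)\qquad\text{and}\qquad S(t,y)=(t,t+y).
\]
The homeomorphisms \((\id\times h)\circ\Psi\) and \(S\circ(\id\times h)\) induce the same map on fundamental groups. They are thus homotopic, and concordant by (b). By (a),
\[
 \sigma(h)\circ\mathrm{pr}_2=\sigma(h)\circ\mathrm{pr}_2\circ S^{-1}\qquad\text{in }[\T^n\times\T^n,\mathrm{TOP}/\mathrm O].
\]
On the diagonal \(\{t=y\}\), the left-hand side restricts to \(\sigma(h)\) and the right-hand side to a constant. Hence \(\sigma(h)\) is null-homotopic and \(M\) is diffeomorphic to \(\T^n\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
If \(n\le4\), then \(10^{-8}\le1/(9n)\) and Theorem~\ref{thm:fibration} applies. If \(n\ge5\), we rescale the metric so that \eqref{eq:twosided} holds. The manifold \(M\) is homeomorphic to \(\T^n\) by Theorem~\ref{thm:main}, and diffeomorphic to it by Propositions~\ref{prop:loops} and~\ref{prop:standard}.
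\end{proof}

\end{document}
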